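# Approximation and finite jet determination of formal CR maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the approximation and finite determination theorems of Baouendi, Mir and Rothschild in three ways.

1. Every formal map from a real-analytic generic submanifold of finite type into an arbitrary real-analytic set can be approximated to any order by holomorphic maps into that set. Nothing is assumed about the map.
2. Finite jet determination holds at points of infinite type, in every codimension, provided the source is generically of finite type.
3. For real-analytic sources of finite type and arbitrary real-analytic targets, a single jet order separates all maps that admit no holomorphic deformation.

The first result proves a conjecture stated by Rothschild. The second proves the finite determination conjecture of Baouendi, Mir and Rothschild.

## 1. Introduction

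We write $H:(M,p)\to(M',p')$ for a formal holomorphic map $(\mathbb C^N,p)\to(\mathbb C^{N'},p')$ sending $M$ into $M'$. This means that $\rho'(H,\bar H)$ vanishes as a formal series on $M$. If $M'$ is a real-analytic set, $\rho'$ is a vector of real generators of its ideal at $p'$. If $M'$ is a smooth submanifold, $\rho'$ is the Taylor series of its defining functions. Finite type is meant in the sense of Kohn and Bloom–Graham.

### 1.1. Approximation

Let $M$ be real-analytic and of finite type. Baouendi, Mir and Rothschild [BMR, Theorems 1.3 and 3.4] proved that finite, and more generally "not totally degenerate", formal maps into generic real-analytic submanifolds can be approximated by holomorphic maps. Later results still restrict either the map or the target:

- Sunyé [S] treated maps of generic full rank.
- Meylan, Mir and Zaitsev [MMZ] treated all maps into real-*algebraic* sets.
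- Mir [M2] treated partially algebraic targets, also for certain nonminimal sources.

For arbitrary real-analytic targets, Lamel and Mir [LM2] proved that a formal map converges unless it sends $M$ into the set of points of infinite D'Angelo type. This does not give approximation of the maps that diverge. The general approximation statement is Conjecture 2.4 of [R]; see also the survey [M1]. We prove it in a stronger form.

**Theorem 1.** *Let $M\subset\mathbb C^N$ be a real-analytic generic submanifold of finite type at $p$, let $M'\subset\mathbb C^{N'}$ be any real-analytic set, and let $H:(M,p)\to(M',p')$ be any formal map. Then there are an integer $r\geq0$, a holomorphic germ $\mathcal H:(M\times\mathbb C^r,(p,0))\to(M',p')$ and a formal map $\sigma:(\mathbb C^N,p)\to(\mathbb C^r,0)$ such that*
$$H(Z)=\mathcal H(Z,\sigma(Z)).$$
*In particular, for every $k$ there is a holomorphic germ $(M,p)\to(M',p')$ with the same $k$-jet as $H$. This last assertion also holds if $M$ is a real-analytic CR submanifold of finite type that is not generic.*

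Finite type cannot be omitted. Kossovskiy and Shafikov [KS] found real-analytic hypersurfaces in $\mathbb C^2$ that are formally but not biholomorphically equivalent.

### 1.2. Finite determination at points of infinite type

Theorem 1.1 of [BMR] says that a finite formal map between generic submanifolds of the same dimension is determined by a finite jet, provided $M$ is of finite type at $p$ and $M'$ is holomorphically nondegenerate. Juhlin [J] extended this to maps whose Jacobian is not identically zero.

In [BMR, §15] it is conjectured that, for automorphisms of a connected real-analytic $M$, finite type at *some* point suffices. This was proved for hypersurfaces in $\mathbb C^2$ by Ebenfelt, Lamel and Zaitsev [ELZ], and for hypersurfaces in $\mathbb C^N$ by Juhlin and Lamel [JL]. To my knowledge it has remained open in higher codimension. See [LM4] for a survey.

Call a smooth generic submanifold $M$ **generically of finite type at $p$** if some determinant formed from $\dim_{\mathbb R}M$ iterated brackets of its $(1,0)$ and $(0,1)$ vector fields has nonzero Taylor series at $p$. The fields themselves count as brackets. If $M$ is connected, real-analytic and of finite type at one point, this holds at every point by analytic continuation.

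Following Lamel and Mir [LM1], call $H$ **holomorphically nondegenerate** if there is no nonzero $V\in\mathbb C[[Z-p]]^{N'}$ with $\rho'_{Z'}(H,\bar H)\,V=0$ on $M$.

**Theorem 2.** *Let $M\subset\mathbb C^N$ be a smooth generic submanifold, generically of finite type at $p$. Let $M'\subset\mathbb C^{N'}$ be a smooth submanifold or a real-analytic set, and let $H^0:(M,p)\to(M',p')$ be a holomorphically nondegenerate formal map. Then there is an integer $K$ such that every formal map $H:(M,p)\to(M',p')$ with $j^K_pH=j^K_pH^0$ equals $H^0$.*

*The hypothesis on $H^0$ holds if $M'\subset\mathbb C^N$ is generic, $\dim M'=\dim M$, $M'$ is holomorphically nondegenerate at $p'$, and $\operatorname{Jac}H^0\not\equiv0$.*

Taking $H^0=\mathrm{id}$ and $H=H_1\circ H_2^{-1}$ proves the conjecture, even for formal automorphisms.

**Corollary.** *Let $M$ be a connected, holomorphically nondegenerate, real-analytic generic submanifold of any codimension, of finite type at some point. For every $p\in M$ there is $K$ such that the formal automorphisms of $(M,p)$ are determined by their $K$-jets.*

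### 1.3. A jet order independent of the map

In [BMR] and in Theorem 2, $K$ depends on $H^0$. In arbitrary codimension $N'-N$, the most general bounds independent of the map that I know of require a Nash (real-algebraic) target. They are due to Lamel and Mir [LM3] and to Lamel, Mir and Rond [LMR]. We remove algebraicity for formal and holomorphic maps. Those two papers also treat $C^\infty$ CR maps, which we do not consider.

A **deformation** of $H$ is a formal map $D:(M\times\mathbb C,(p,0))\to(M',p')$ with $D(Z,0)=H(Z)$ and $\partial_sD(Z,s)\not\equiv0$; compare [LM2]. If one exists, $H$ is **deformable**.

A deformable map is not determined by any finite jet. Indeed, for large $k$ the maps $D(Z,(Z_1-p_1)^k)$ differ from $H$ and have the same $(k-1)$-jet as $H$.

**Theorem 3.** *Let $M\subset\mathbb C^N$ be a real-analytic generic submanifold of finite type, and $M'\subset\mathbb C^{N'}$ a real-analytic set. Let $S\subset M$ and $S'\subset M'$ be compact. There is an integer $K$ such that, for all $p\in S$ and $p'\in S'$, two nondeformable formal maps $(M,p)\to(M',p')$ with the same $K$-jet are equal.*

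*The following maps are nondeformable:*

- *(a) all formal maps, if $M'$ contains no nonconstant holomorphic disc;*
- *(b) holomorphic germs that do not send $(M,p)$ into the closure of the union of the nonconstant holomorphic discs in $M'$;*
- *(c) holomorphically nondegenerate formal maps.*

Case (a) includes every strictly pseudoconvex real-analytic hypersurface $M'$, of any dimension.

**Example.** Let $M=M'=\{w=\bar w e^{i|z|^2}\}$ near $0\in\mathbb C^2$. This hypersurface is Levi nondegenerate where $w\ne0$. For every $k\geq 1$, the self-maps $(\sqrt k\,z,w^k)$ and $(\sqrt k\,z,2w^k)$ have nonzero Jacobians and the same $(k-1)$-jet. So $K$ must depend on $H^0$ in Theorem 2, and generic finite type does not suffice in Theorem 3.

## 2. Preliminaries

Take $p=0$, and let $n$ be the CR dimension of $M$. In normal coordinates $Z=(z,w)$, $\zeta=(\chi,\tau)$, with $z,\chi\in\mathbb C^n$, the complexification of $M$ is
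$$\mathcal M=\{w=Q(z,\zeta)\}=\{\tau=\bar Q(\chi,Z)\}.$$
It is invariant under $(Z,\zeta)\mapsto(\bar\zeta,\bar Z)$. Put
$$A(Z,\chi)=(\chi,\bar Q(\chi,Z)),\qquad B(\zeta,z)=(z,Q(z,\zeta)).$$
Both $(Z,\chi)$ and $(z,\zeta)$ are coordinate systems on $\mathcal M$, and $B(A(Z,\chi),z)=Z$. These objects are formal if $M$ is smooth and holomorphic if $M$ is real-analytic.

Limits of formal series are taken in the Krull topology, in which every ideal of $\mathbb C[[x]]$ is closed. We use three standard facts.

**(F1)** If the generic rank of a formal map $\varphi$ equals the dimension of its target, then $h\circ\varphi=0$ implies $h=0$ [BER, Proposition 5.3.5].

**(F2)** A formal solution $f(x)$ of convergent equations $R(x,f(x))=0$ is a limit of convergent solutions (Artin [A]). If $f(0)=0$, there are a convergent $\mathcal F(x,\sigma)$ and a formal $\sigma(x)$, both vanishing at $0$, with $R(x,\mathcal F(x,\sigma))\equiv0$ and $f(x)=\mathcal F(x,\sigma(x))$ (Płoski [P]).

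For real-analytic $M$, define the Segre chains starting at $\varepsilon\in\mathbb C^N$ by $\Gamma_0(\varepsilon)=\varepsilon$ and
$$\Gamma_{j+1}(t,\chi,s,\varepsilon)=B\big(A(\Gamma_j(t,\varepsilon),\chi),\ z(\Gamma_j(t,\varepsilon))+s\big).\tag{1}$$
Here $t\in\mathbb C^{2nj}$, $\chi,s\in\mathbb C^n$, and $z(\cdot)$ denotes the $z$-component. We have $\Gamma_{j+1}|_{s=0}=\Gamma_j$ and $\Gamma_j(0,\varepsilon)=\varepsilon$. Up to a linear change of $t$, the map $\Gamma_j(t,0)$ is the iterated Segre map $v^{2j}$ of [BMR, §8].

**(F3)** If $M$ is of finite type at $0$ and $j$ is large, then $\varphi(t)=\Gamma_j(t,0)$ has rank $N$ at points of $\varphi^{-1}(0)$ arbitrarily close to $0$ [BER, Theorem 10.5.5]. By the curve selection lemma there is then a holomorphic curve $\gamma$ with $\gamma(0)=0$ and $\varphi\circ\gamma=0$, such that $\varphi$ has rank $N$ at $\gamma(\lambda)$ for all small $\lambda\neq0$.

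## 3. Proof of Theorem 1

In this section all formal maps vanish at the origin.

Let $f\in\mathbb C[[x]]^q$, and let $I\subset\mathbb C[[x]]$ be an ideal generated by monomials. A **relation of $f$ modulo $I$** is a *convergent* series $R(x,u)$ with $R(x,f(x))\in I$. Let $\operatorname{Cl}(f;I)$ be the set of formal maps $\tilde f$ such that $R(x,\tilde f(x))\in I$ for every such relation $R$. Write $\operatorname{Cl}(f)=\operatorname{Cl}(f;0)$.

**Lemma 4.** *The map $f$ is a limit of convergent elements of $\operatorname{Cl}(f;I)$.*

*Proof.* The relations form an ideal of $\mathbb C\{x,u\}$, with finitely many generators $R_i$. Write $R_i(x,f)=\sum_k a_{ik}m_k$, where the monomials $m_k$ generate $I$. Apply Artin's theorem to these equations in the unknowns $(f,a_{ik})$. ∎

The main step says that an analytic relation between $F(Z)$ and $G(\zeta)$ on $\mathcal M$ follows from the relations satisfied by $F$ and by $G$ separately.

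**Proposition 5.** *Let $M$ be real-analytic, generic and of finite type at $0$. Let $\Theta$ be a convergent map, and let $F(Z)$, $G(\zeta)$ be formal maps with*
$$\Theta(Z,\zeta,F(Z),G(\zeta))=0\quad\text{on }\mathcal M.$$
*Then the same identity holds for every $\tilde F\in\operatorname{Cl}(F)$ and every $\tilde G\in\operatorname{Cl}(G)$.*

The use of Artin's theorem along Segre chains comes from [BMR] and [MMZ]. The new ingredient is Step 2 below, which passes to the limit alternately in $F$ and in $G$ and so needs no rank hypothesis.

*Proof.* It suffices to replace $F$ by $\tilde F$ while keeping $G$. By the symmetry of $\mathcal M$, the same result applied to the pair $(\tilde F,G)$ then replaces $G$ by $\tilde G$.

**Step 1: an ideal independent of $\zeta$.** Expand
$$\Phi(Z,\chi,u):=\Theta\big(Z,A(Z,\chi),u,G(A(Z,\chi))\big)=\sum_\alpha\Phi_\alpha(Z,u)\chi^\alpha .$$
Let $J\subset\mathbb C[[Z,u]]$ be the ideal generated by the components of all the $\Phi_\alpha$. For formal maps $a(x)$, $u(x)$, let $J(a,u)\subset\mathbb C[[x]]$ be the ideal generated by the series $h(a,u)$, $h\in J$. We know that $J(Z,F)=0$, and we must prove that $J(Z,\tilde F)=0$.

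The components of the $\partial_\chi^\alpha\Phi$ generate $J\,\mathbb C[[Z,\chi,u]]$. Since ideals are closed, one inclusion follows from the expansion above and the other from
$$\alpha!\,\Phi_\alpha=\sum_\beta\frac{(-\chi)^\beta}{\beta!}\,\partial_\chi^{\alpha+\beta}\Phi .$$
By Noetherianity, finitely many of these derivatives suffice. By the chain rule they form a vector
$$\Psi(Z,\zeta,u,G_1(\zeta))\big|_{\zeta=A(Z,\chi)},$$
where $\Psi$ is convergent and $G_1$ is a finite jet of $G$ minus its value at $0$. Hence, for every formal map $(a(x),b(x))$ into $\mathcal M$ and every $u(x)$,
$$J(a,u)\ \text{ is generated by the components of }\ \Psi(a,b,u,G_1(b)).\tag{2}$$

**Step 2: propagation.** We prove by induction on $j$:

$(*_j)$ *For every $l\ge1$ and every $u\in\operatorname{Cl}(F\circ\Gamma_j;(\varepsilon)^l)$, we have $J(\Gamma_j,u)\subset(\varepsilon)^l$.*

For $j=0$, let $g_0$ be the Taylor polynomial of degree $l-1$ of $G_1(A(\varepsilon,0))$. By (2), the components of $\Psi(\varepsilon,A(\varepsilon,0),u,g_0(\varepsilon))$ are relations of $F$ modulo $(\varepsilon)^l$. Every element of $\operatorname{Cl}(F;(\varepsilon)^l)$ satisfies them, and (2) gives $(*_0)$.

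Assume $(*_j)$ and fix $l$. Put $y=(t,\chi,\varepsilon)$, regard $\Gamma_{j+1}$ as a function of $(y,s)$, and define
$$\eta(y)=A(\Gamma_j(t,\varepsilon),\chi),\qquad g(y)=G_1(\eta(y)),\qquad f(y,s)=F(\Gamma_{j+1}(y,s)),$$
$$R(y,s,u,v)=\Psi(\Gamma_{j+1}(y,s),\eta(y),u,v).$$
The map $R$ is convergent, and $g$ does not depend on $s$. By (1), $(\Gamma_{j+1},\eta)$ maps into $\mathcal M$. So (2) shows that, for every $u(y,s)$,
$$J(\Gamma_{j+1},u)\ \text{ is generated by the components of }\ R(y,s,u,g).\tag{3}$$

We first show that
$$R(y,s,f,\tilde g)\equiv0\pmod{(\varepsilon)^l}\qquad\text{for every }\tilde g(y)\in\operatorname{Cl}(g;(\varepsilon)^l).\tag{4}$$
The germ $(t,\varepsilon)\mapsto(t,\Gamma_j(t,\varepsilon))$ is biholomorphic. Hence $\Gamma_{j+1}(y,s)=\Gamma_j(t,E(y,s))$ for a convergent map $E$ with $E(y,0)=\varepsilon$. In particular the components of $E$ lie in the ideal $(\varepsilon,s)$.

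Fix $m\ge0$. By Lemma 4 and $(*_j)$, there are convergent maps $u_i(t,\varepsilon)\to F\circ\Gamma_j$ with $J(\Gamma_j,u_i)\subset(\varepsilon)^{l+m}$. The maps $f_i(y,s)=u_i(t,E(y,s))$ are convergent and tend to $f$. Substituting $E$ for $\varepsilon$ and using (3), we get
$$R(y,s,f_i,g)\equiv0\pmod{(\varepsilon,s)^{l+m}}.$$

Let $R_{i\beta}(y,v)$ be the coefficient of $s^\beta$ in the convergent map $R(y,s,f_i(y,s),v)$. Since $g$ is independent of $s$, the last congruence gives
$$R_{i\beta}(y,g(y))\equiv0\pmod{(\varepsilon)^l},\qquad|\beta|\le m.$$
These are relations of $g$ modulo $(\varepsilon)^l$, so $\tilde g$ satisfies them too. Thus the coefficient of $s^\beta$ in $R(y,s,f_i,\tilde g)$ vanishes modulo $(\varepsilon)^l$ for $|\beta|\le m$. Letting $i\to\infty$ gives the same statement with $f$ in place of $f_i$. Since $m$ is arbitrary, (4) follows.

Now use Lemma 4 to choose convergent $g_k\in\operatorname{Cl}(g;(\varepsilon)^l)$ with $g_k\to g$. By (4), the components of the convergent map $R(y,s,u,g_k(y))$ are relations of $f$ modulo $(\varepsilon)^l$. Therefore every $\tilde f\in\operatorname{Cl}(f;(\varepsilon)^l)$ satisfies
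$$R(y,s,\tilde f,g_k)\equiv0\pmod{(\varepsilon)^l}\qquad\text{for all }k.$$
Let $k\to\infty$ and apply (3). This gives $J(\Gamma_{j+1},\tilde f)\subset(\varepsilon)^l$, which is $(*_{j+1})$.

**Step 3: descent.** Take $j$, $\varphi$ and $\gamma$ as in (F3), and let $\tilde F\in\operatorname{Cl}(F)$. We claim that
$$\tilde F\circ\varphi\in\operatorname{Cl}(F\circ\varphi).\tag{5}$$
Let $R(t,u)$ be a relation of $F\circ\varphi$. For a formal map $Y(Z)$, put
$$S_Y(\lambda,h)=R\big(\gamma(\lambda)+h,\ Y(\varphi(\gamma(\lambda)+h))\big).$$
Because $\varphi\circ\gamma=0$, this is a formal power series in $h$ whose coefficients are holomorphic in $\lambda$ on a fixed small disc. Expanding these coefficients at $\lambda=0$ shows that $S_Y=0$ if and only if $R(t,Y(\varphi(t)))=0$. In particular $S_F=0$.

Fix a small $\lambda\ne0$. Choose holomorphic coordinates $(Z,\xi)$ centred at $\gamma(\lambda)$ in which $\varphi(Z,\xi)=Z$. In these coordinates $R=\sum_\beta R_\beta(Z,u)\xi^\beta$, with each $R_\beta$ convergent. The identity $S_F(\lambda,\cdot)=0$ says that every $R_\beta$ is a relation of $F$. Hence $S_{\tilde F}(\lambda,\cdot)=0$. This holds for all small $\lambda\neq0$, so $S_{\tilde F}=0$, and (5) follows.

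Since $\varphi=\Gamma_j|_{\varepsilon=0}$, statement (5) says that $\tilde F\circ\Gamma_j\in\operatorname{Cl}(F\circ\Gamma_j;(\varepsilon))$. Apply $(*_j)$ with $l=1$ and set $\varepsilon=0$. We obtain $J(\varphi,\tilde F\circ\varphi)=0$, and (F1) gives $J(Z,\tilde F)=0$. ∎

*Proof of Theorem 1.* Take $p=0$ and $p'=0$. Apply Płoski's theorem to generators of the ideal of relations of $H$. We obtain $H=\mathcal H(Z,\sigma(Z))$, where $\mathcal H(Z,\sigma)$ is convergent and satisfies all relations of $H$ identically in $\sigma$.

For all $a,b\in\mathbb C^r$ we therefore have $\mathcal H(Z,Z_1a)\in\operatorname{Cl}(H)$ and $\bar{\mathcal H}(\zeta,\zeta_1b)\in\operatorname{Cl}(\bar H)$. Proposition 5 with $\Theta=\rho'$ gives
$$\rho'\big(\mathcal H(Z,Z_1a),\bar{\mathcal H}(\zeta,\zeta_1b)\big)=0\quad\text{on }\mathcal M\times\mathbb C^{2r}.$$
The self-map $(Z,\zeta,a,b)\mapsto(Z,\zeta,Z_1a,\zeta_1b)$ of $\mathcal M\times\mathbb C^{2r}$ has full generic rank. By (F1), $\rho'(\mathcal H(Z,\sigma),\bar{\mathcal H}(\zeta,\sigma'))=0$ on $\mathcal M\times\mathbb C^{2r}$. So $\mathcal H$ sends $M\times\mathbb C^r$ into $M'$. Truncating $\sigma(Z)$ gives the approximations.

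If $M$ is only CR, choose coordinates $(Z^1,Z^2)$ in which $M=M_1\times\{0\}$ with $M_1$ generic. Approximate $H(Z^1,0)$ as above. Then add the $k$-th Taylor polynomial of $H(Z^1,Z^2)-H(Z^1,0)$, which vanishes on $M$. ∎

## 4. Proof of Theorem 2

We show that the linearization of the mapping equation at $H^0$ implies a linear equation in the Euler vector field, and then compare orders of vanishing. Singular differential equations were used for finite determination in $\mathbb C^2$ in [ELZ]. Here we obtain the equation from Gabber's theorem.

Take $p=0$ and $p'=0$. Let $x=(Z,\chi)$, and let $\mathbb K$ be the field of fractions of $\mathbb C[[x]]$. We use the following vector fields on $\mathcal M$:

- $\bar L_j=\partial/\partial\chi_j$ in the coordinates $(Z,\chi)$;
- $L_j=\partial/\partial z_j$ and $T_k=\partial/\partial\zeta_k$ in the coordinates $(z,\zeta)$.

Generic finite type means that the $L_j$, the $\bar L_j$ and their iterated brackets span $\bigoplus_i\mathbb K\,\partial_{x_i}$ over $\mathbb K$.

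Let $\mathcal D=\mathbb K\langle\partial_{x_1},\dots,\partial_{x_{N+n}}\rangle$ be the ring of differential operators, filtered by order. Its graded ring is the polynomial ring $\mathbb K[\xi]$.

**Gabber's theorem [Gb].** *Let $\mathcal D$ be a filtered $\mathbb Q$-algebra whose graded ring is commutative and Noetherian. For every left ideal $I\subset\mathcal D$, the radical $\sqrt{\operatorname{gr}I}$ is closed under the Poisson bracket.*

The Poisson bracket of the symbols of two vector fields is the symbol of their commutator.

Put $a=\rho'_{Z'}(H^0,\bar H^0)$ and $b=\rho'_{\zeta'}(H^0,\bar H^0)$, regarded as matrices over $\mathbb C[[x]]$. Let $\mathcal N$ be the left $\mathcal D$-module with generators $U=(U_1,\dots,U_{N'})$ and $W=(W_1,\dots,W_{N'})$, subject to
$$\bar L_jU=0,\qquad L_jW=0\quad(1\le j\le n),\qquad aU+bW=0.\tag{6}$$

**Lemma 6.** *Each submodule $\mathcal DU_i\subset\mathcal N$ is finite-dimensional over $\mathbb K$.*

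*Proof.* Write $a=\sum_\alpha a_\alpha(Z)\chi^\alpha$. The rows of all the $a_\alpha$ together have rank $N'$ over the fraction field of $\mathbb C[[Z]]$. Otherwise, clearing denominators would give a nonzero $V(Z)$ with $aV=0$. Since $\bar L^\alpha a|_{\chi=0}=\alpha!\,a_\alpha$, there is $k$ such that the rows of the matrices $\bar L^\alpha a$, $|\alpha|\le k$, span $\mathbb K^{N'}$.

In $\mathcal N$ we have $(\bar L^\alpha a)U=-\bar L^\alpha(bW)$. So each $U_i$ is a $\mathbb K$-linear combination of derivatives of $W$ of order at most $k$. The fields $L$ and $T$ are the coordinate fields of $(z,\zeta)$, and $L_jW=0$. Therefore $U_i$ lies in
$$\mathcal V=\operatorname{span}_{\mathbb K}\{T^\beta W_h:\ |\beta|\le k,\ 1\le h\le N'\}.$$
This space is finite-dimensional and stable under each $L_j$. Hence $U_i,L_jU_i,L_j^2U_i,\dots$ are linearly dependent over $\mathbb K$.

Let $I\subset\mathcal D$ be the annihilator of $U_i$. It contains each $\bar L_j$. By the previous paragraph, for each $j$ it also contains an operator $L_j^r+c_1L_j^{r-1}+\dots+c_r$ with coefficients in $\mathbb K$. Thus $\sqrt{\operatorname{gr}I}$ contains the symbols of all the $L_j$ and $\bar L_j$.

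By Gabber's theorem it contains the symbols of all their iterated brackets, and hence $\xi_1,\dots,\xi_{N+n}$. Consequently $\dim_{\mathbb K}\mathcal D/I=\dim_{\mathbb K}\mathbb K[\xi]/\operatorname{gr}I<\infty$. ∎

*Proof of Theorem 2.* Let $\theta=\sum_h x_h\partial_{x_h}$. By Lemma 6, for each $i$ there is a nonzero operator $P_i=\sum_r p_{ir}(x)\theta^r$ with $P_iU_i=0$ in $\mathcal N$. So in the free module, $P_iU_i$ is a $\mathcal D$-linear combination of the left-hand sides in (6).

Multiply this identity on the left by a common denominator, so that all operators in it have coefficients in $\mathbb C[[x]]$. We obtain rows $S_i$ of differential operators with coefficients in $\mathbb C[[x]]$, of order at most some $q$, such that
$$P_iu_i=S_i(au+bv)\tag{7}$$
for all $u,v\in\mathbb C[[x]]^{N'}$ satisfying $\bar L_ju=0$ and $L_jv=0$ for all $j$.

Let $\mu_i=\min_r\operatorname{ord}p_{ir}$, and let $p^*_{ir}$ be the homogeneous part of $p_{ir}$ of degree $\mu_i$. The polynomial $\pi_i(x,k)=\sum_rp^*_{ir}(x)k^r$ is nonzero. Choose $K\ge q+\max_i\mu_i$ such that $\pi_i(\cdot,k)\not\equiv0$ for all $i$ and all integers $k>K$.

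Suppose that $H:(M,0)\to(M',0)$ has the same $K$-jet as $H^0$ but $H\ne H^0$. Put
$$u=(H-H^0)(Z),\qquad v=(\bar H-\bar H^0)(\zeta),\qquad k=\operatorname{ord}u>K.$$
Then $\bar L_ju=0$, $L_jv=0$ and $\operatorname{ord}v\ge k$. Both $\rho'(H,\bar H)$ and $\rho'(H^0,\bar H^0)$ vanish on $\mathcal M$, so Taylor's formula gives $\operatorname{ord}(au+bv)\ge2k$. The right side of (7) therefore has order at least $2k-q$.

Choose $i$ with $\operatorname{ord}u_i=k$, and let $u_i^*$ be the lowest homogeneous part of $u_i$. The part of degree $k+\mu_i$ on the left side of (7) is $\pi_i(x,k)\,u_i^*\ne0$. Hence $k+\mu_i\ge2k-q$, which contradicts $k>K$. This proves the first assertion.

For the second assertion, note that holomorphic nondegeneracy of $H^0$ does not depend on the choice of generators $\rho'$. Use the generators $\tau'-\bar Q'(\chi',Z')$, and write $H^0=(f,g)$ in the corresponding coordinates $(z',w')$. Suppose that
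$$\bar Q'_{Z'}\big(\bar f(A(Z,\chi)),H^0(Z)\big)V(Z)=0.$$
The Jacobian of $(H^0(Z),\bar H^0(\zeta))$ is nonzero on $\mathcal M$. So the induced map $\mathcal M\to\mathcal M'$, namely $(Z,\chi)\mapsto(H^0(Z),\bar f(A(Z,\chi)))$, has generic rank $N+n$. Its Jacobian matrix is block triangular, so $(Z,\chi)\mapsto(Z,\bar f(A(Z,\chi)))$ also has generic rank $N+n$. By (F1),
$$\bar Q'_{Z'}(\chi',H^0(Z))V(Z)=0.$$

Write $\bar Q'=\sum_\alpha q_\alpha(Z')\chi'^\alpha$. Holomorphic nondegeneracy of $M'$ means that the gradients of the components of the $q_\alpha$ have generic rank $N$ [BMR, Lemma 13.1]. By (F1) this remains true after substituting $Z'=H^0(Z)$. Hence $V=0$. ∎

## 5. Proof of Theorem 3

We show that every nondeformable map is a generically nonsingular solution of one of finitely many analytic systems. O-minimality then bounds orders of vanishing along Segre varieties, and Segre chains propagate the bound.

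### 5.1. Reductions

We first check (a)–(c). Let $D$ be a deformation of $H$. The manifold $M\times\mathbb C$ is generic and of finite type.

(a) Theorem 1 approximates $D$ by a holomorphic germ $\tilde D:M\times\mathbb C\to M'$ that still depends on $s$. Since $M$ is generic, $\tilde D(Z,\cdot)$ is a nonconstant disc in $M'$ for a dense set of points $Z\in M$ near $p$.

(b) If $H$ converges, apply Artin's theorem to the relations of $D$ together with the equation $D=H+sV$, where $V(Z,s)$ is a further unknown. By Proposition 5, this gives $\tilde D$ as in (a) with $\tilde D(Z,0)=H(Z)$. So $H(Z)$ lies on a nonconstant disc in $M'$ for a dense set of $Z\in M$ near $p$.

(c) Write $D=H+s^mV(Z)+O(s^{m+1})$ with $V\neq0$. The coefficient of $s^m$ in $\rho'(D(Z,s),\bar H(\zeta))=0$ gives $\rho'_{Z'}(H,\bar H)V=0$ on $\mathcal M$.

Next, *a nondeformable formal map converges*. This is due to Lamel and Mir [LM2], and it also follows from Theorem 1. Indeed, if $H=\mathcal H(Z,\sigma(Z))$ diverges, then $\mathcal H$ depends on $\sigma$. So $\mathcal H(Z,\sigma(Z)+sc)$ is a deformation of $H$ for generic $c\in\mathbb C^r$.

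It remains to treat holomorphic germs. By compactness, it suffices to find a $K$ that works for all $(p,p')$ near a given point of $S\times S'$, which we take to be $(0,0)$.

Let $\Delta\subset\mathcal M$ be a small closed polydisc about $0$ in the coordinates $x=(z,\zeta)$. Let $\Delta'\subset\mathbb C^{N'}$ be a small closed polydisc about $0$ such that $\rho'$ is holomorphic near $\Delta'\times\Delta'$ and defines $M'$ near $\Delta'$.

For $p\in M$ with $x_p:=(p,\bar p)$ in the interior of $\Delta$, let $\mathscr H_p$ be the set of nondeformable holomorphic germs $H:(M,p)\to M'$ with $H(p)$ in the interior of $\Delta'$.

### 5.2. Finitely many systems

A *parameter space* is a product $P=(\Delta')^a\times\mathbb C^b$. Let $\mathcal R(P)$ be the ring of functions of $(x,u,v)\in\Delta\times\Delta'\times P$ that are polynomials in the $\mathbb C^b$ variables, with coefficients holomorphic near $\Delta\times(\Delta')^{a+1}$. The ring of germs of holomorphic functions on a compact polydisc is Noetherian (Frisch [F]), so $\mathcal R(P)$ is Noetherian.

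An *$e$-system* is a vector $\Psi\in\mathcal R(P)^e$, for some $P$. We say that $H\in\mathscr H_p$ *solves* $\Psi$ if there is a holomorphic germ $G(\zeta)$ at $\bar p$, with values in the interior of $P$, such that near $x_p$ on $\mathcal M$
$$\Psi(x,H(Z),G(\zeta))\equiv0\quad\text{and}\quad\Psi_u(x,H(Z),G(\zeta))\text{ has generic rank }e.$$

**Lemma 7.** *For each $e=0,\dots,N'$ there is a finite set $\mathcal S_e$ of $e$-systems such that every element of every $\mathscr H_p$ solves a member of $\mathcal S_e$.*

The proof is a uniform version of the construction of deformations in [LM2].

*Proof.* For $e=0$, take the empty system. Suppose $\mathcal S_e$ has been constructed, with $e<N'$.

*Construction of $\mathcal S_{e+1}$.* Take $\Psi\in\mathcal S_e$, with parameter space $P$. Take one of the finitely many splittings $u=(u',u'')$ in which $u''$ consists of $e$ of the coordinates, and let $u_1$ denote the first coordinate of $u'$. Put
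$$\delta=\det\Psi_{u''},\qquad X=\delta\,\partial_{u_1}-\big(\operatorname{adj}(\Psi_{u''})\Psi_{u_1}\big)\cdot\partial_{u''}.$$
For $e=0$ this means $\delta=1$ and $X=\partial_{u_1}$. We have $X\Psi=0$.

Enlarge $P$ to a parameter space $P^+$ by adding polynomial variables $c_1,\dots,c_N\in\mathbb C^{\dim P}$ and a variable $v^*\in\Delta'$. With $\bar L_j$ as in §4, acting on $x$, put
$$\Psi_j=\bar L_j\Psi+\sum_{k=1}^N(\bar L_j\zeta_k)\,\Psi_v\,c_k,\qquad1\le j\le n.$$
For any maps $y(x)$ and $G(\zeta)$, the chain rule gives
$$\bar L_j\big[\Psi(x,y,G)\big]=\Psi_j(x,y,G,\partial G)+\Psi_u(x,y,G)\,\bar L_jy.\tag{8}$$

Let $\mathcal T\subset\mathcal R(P^+)$ be the finite set of components of the $\Psi_j$ and of $\rho'(u,v^*)$. By Noetherianity there is $k_0$ such that, for each $T\in\mathcal T$, every $X^kT$ lies in the ideal $(T,XT,\dots,X^{k_0}T)$. Let $\mathcal S_{e+1}$ consist of all the systems
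$$(\Psi,X^kT),\qquad T\in\mathcal T,\quad0\le k<k_0,$$
for all choices of $\Psi$ and of the splitting.

Suppose that $H\in\mathscr H_p$ solves no member of $\mathcal S_{e+1}$. We will construct a deformation of $H$, which is a contradiction.

*A flow.* Choose $\Psi\in\mathcal S_e$ solved by $H$, a corresponding $G$, and a splitting for which $d(x):=\delta(x,H(Z),G(\zeta))\not\equiv0$. Define the holomorphic germ $Y(x,s)$ by
$$\partial_sY=X(x,Y,G(\zeta)),\qquad Y(x,0)=H(Z),$$
where $X$ is identified with its vector of coefficients. Then $\Psi(x,Y,G)=0$.

Let $W(\zeta)$ be any holomorphic germ at $\bar p$ with values in the interior of $\Delta'$, and put $G^+=(G,\partial G,W)$. We claim that for $T\in\mathcal T$,
$$T(x,H,G^+)\equiv0\quad\Longrightarrow\quad T(x,Y,G^+)\equiv0.\tag{9}$$
Suppose not. By Taylor expansion in $s$, there is a least $k$ with $(X^kT)(x,H,G^+)\not\equiv0$, and $1\le k\le k_0$. The system $(\Psi,X^{k-1}T)$ vanishes along $(H,G^+)$. Its $u$-Jacobian there has generic rank $e+1$, because the rows of $\Psi_u$ annihilate $X$ and the last row does not. So $H$ solves a member of $\mathcal S_{e+1}$, contrary to assumption. This proves (9).

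*The orbits do not depend on $\chi$.* Use the coordinates $(Z,\chi)$ on a small polydisc about $x_p$. Formula (8) with $y=H(Z)$ gives $\Psi_j(x,H,G,\partial G)=0$. By (9), also $\Psi_j(x,Y,G,\partial G)=0$.

Where $d(x)\ne0$, we can reparametrize the curve germ $s\mapsto Y(x,s)$ by $\lambda=Y_1-H_1(Z)$. Call the result $y(x,\lambda)=(y',y'')$. Then $y'=H'(Z)+(\lambda,0,\dots,0)$, where $H'$ is the $u'$-part of $H$. Thus $\bar L_jy'=0$. Now (8) gives $\Psi_{u''}\bar L_jy''=0$, so $\bar L_jy=0$.

For fixed $Z$, the set $\{\chi:d(Z,\chi)\ne0\}$ is connected or empty. Hence the curve germ parametrized by $Y(Z,\chi,\cdot)$ is the same for all $\chi$ in this set.

*The deformation.* Fix $\chi_0$ with $d(\cdot,\chi_0)\not\equiv0$, and put $D(Z,s)=Y(Z,\chi_0,s)$. This map is holomorphic near $(p,0)$. It satisfies $D(Z,0)=H(Z)$ and $\partial_sD_1(Z,0)=d(Z,\chi_0)\not\equiv0$. For every $W$ as above,
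$$\rho'(H(Z),W(\zeta))=0\text{ on }\mathcal M\quad\Longrightarrow\quad\rho'(D(Z,s),W(\zeta))=0\text{ on }\mathcal M\times\mathbb C.\tag{10}$$
Indeed, (9) gives this with $Y$ in place of $D$. The maps $Y$ and $D$ trace the same curve germ wherever $d(Z,\chi)\,d(Z,\chi_0)\ne0$, and the identity theorem gives (10).

Apply (10) with $W=\bar H$ and conjugate. Since $\rho'$ is real, we get $\rho'(H(Z),\bar D(\zeta,s'))=0$ on $\mathcal M$ for all small $s'$. Apply (10) again with $W=\bar D(\cdot,s')$. We obtain $\rho'(D(Z,s),\bar D(\zeta,s'))=0$ on $\mathcal M\times\mathbb C^2$. So $D$ is a deformation of $H$, the desired contradiction. ∎

### 5.3. A uniform bound on orders of vanishing

**Lemma 8.** *For every $l\ge0$ there is an integer $m(l)$, independent of $p$ and of the maps, with the following property. Let $H,\tilde H\in\mathscr H_p$, and let $f$ be a component of $\partial^\alpha(H-\tilde H)$ with $|\alpha|\le l$. For every $(z_0,\zeta_0)$ sufficiently close to $x_p$, the germ at $z_0$ of $z\mapsto f(B(\zeta_0,z))$ is either zero or of order at most $m(l)$.*

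The neighbourhood of $x_p$ may depend on $H$ and $\tilde H$.

*Proof.* Let $H$ and $\tilde H$ solve $\Psi,\tilde\Psi\in\mathcal S_{N'}$, with corresponding germs $G$ and $\tilde G$. Apply $\partial_Z^\beta$, $|\beta|\le l$, in the coordinates $(Z,\chi)$, to both identities. For $\mathbf U(Z)=(\partial^\beta H,\partial^\beta\tilde H)_{|\beta|\le l}$ we obtain a square system
$$\Xi(x,\mathbf U(Z),\mathbf G(\zeta))=0,$$
where $\mathbf G$ consists of the $l$-jets of $G$ and $\tilde G$.

The map $\Xi(x,U,v)$ depends only on $\Psi$, $\tilde\Psi$ and $l$. It is holomorphic near a compact polydisc in some of its variables and polynomial in the others. The matrix $\Xi_U$ is block triangular, with diagonal blocks $\Psi_u$ and $\tilde\Psi_u$. Hence
$$\omega(x):=\det\Xi_U(x,\mathbf U(Z),\mathbf G(\zeta))\not\equiv0.$$
Also $f=\ell(\mathbf U)$, where $\ell$ is one of finitely many linear forms.

Consider the sets
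$$\big\{(\lambda,U):\ \Xi\big((z+\lambda c,\zeta),U,v\big)=0,\quad\ell(U)=a\big\},\tag{11}$$
indexed by $(z,\zeta,c,v,a)$. Here $\lambda\in\mathbb C$, and the nonpolynomial arguments of $\Xi$ are restricted to their compact polydiscs. This family is globally subanalytic, that is, definable in the o-minimal structure $\mathbb R_{\mathrm{an}}$. The members of such a family have a uniformly bounded number of connected components (Gabrielov [Ga]; see [DM]). Let $m(l)$ be a bound valid for the finitely many pairs $(\Xi,\ell)$.

Suppose the germ in the statement has finite order $k\ge1$. Choose $c\in\mathbb C^n$ such that $f(B(\zeta_0,z_0+\lambda c))$ has order $k$ at $\lambda=0$. Choose a small closed disc about $0$ in which this function has no other zero. Take $(z,\zeta)$ very close to $(z_0,\zeta_0)$ with $\omega(z,\zeta)\ne0$, and put $h(\lambda)=f(B(\zeta,z+\lambda c))$.

By Rouché's theorem, $h-a$ has $k$ zeros in the disc, counted with multiplicity, for all small $a$. The functions $h'(\lambda)$ and $\omega(z+\lambda c,\zeta)$ have finitely many zeros in the disc. So for a suitable $a$, the zeros $\lambda_1,\dots,\lambda_k$ of $h-a$ are distinct and satisfy $\omega(z+\lambda_ic,\zeta)\neq0$.

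Take $v=\mathbf G(\zeta)$ in (11), and put $U(\lambda)=\mathbf U(B(\zeta,z+\lambda c))$. By the implicit function theorem, near $(\lambda_i,U(\lambda_i))$ the equation $\Xi=0$ defines exactly the graph of $U(\lambda)$. On this graph the equation $\ell(U)=a$ reads $h(\lambda)=a$. Therefore the $k$ points $(\lambda_i,U(\lambda_i))$ are isolated in the set (11), and $k\le m(l)$. ∎

### 5.4. End of the proof

Write $p=(z_p,w_p)$ and put $t_{j,p}=(\bar z_p,0,\dots,\bar z_p,0)\in\mathbb C^{2nj}$. Then $\Gamma_j(t_{j,p},p)=p$ and $A(p,\bar z_p)=\bar p$. For $H,\tilde H\in\mathscr H_p$, consider the statement

$V(j,l)$: *$\ \partial^\alpha(H-\tilde H)$ vanishes at $\Gamma_j(t,p)$ for all $|\alpha|\le l$ and all $t$ near $t_{j,p}$.*

We claim that $V(j,l+m(l))$ implies $V(j+1,l)$. Let $f$ be as in Lemma 8. For $(t,\chi)$ near $(t_{j,p},\bar z_p)$, put
$$z_0=z(\Gamma_j(t,p)),\qquad\zeta_0=A(\Gamma_j(t,p),\chi).$$
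By $V(j,l+m(l))$, the function $f(B(\zeta_0,z))$ has order greater than $m(l)$ at $z_0$. By Lemma 8 it vanishes identically near $z_0$. In view of (1), this proves the claim.

Fix $j$ as in (F3). Applying the claim $j$ times gives an integer $K$, independent of $p$, $H$ and $\tilde H$, such that $V(0,K)$ implies $V(j,0)$. The statement $V(0,K)$ says exactly that $j^K_pH=j^K_p\tilde H$.

For $p$ near $0$, the map $\Gamma_j(\cdot,p)$ is holomorphic on a fixed polydisc containing $t_{j,p}$. By (F3) and continuity it has rank $N$ somewhere in this polydisc, and hence on a dense open subset. So $V(j,0)$ forces $H-\tilde H$ to vanish on open sets arbitrarily close to $p$. Therefore $H=\tilde H$. ∎
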